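\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=28mm]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\pa}{\partial}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{Global Stability of Most Small Solutions of the Kirchhoff Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that most small solutions of the Kirchhoff equation on an interval exist and are stable for all time. The data are drawn from a Gaussian measure on the ball of radius $\e$ in a Sobolev space of large but fixed index, or in a Gevrey or analytic space. With probability at least $1-\e^{1/11}$, every linear action stays forever within a factor $1\pm\e$ of its initial value, and the solution is almost periodic and dense in a full dimensional invariant torus. The time previously known in Sobolev spaces was $\e^{-r}$, with an index of order $r^2$. The proof is a KAM iteration without external parameters, in which the Fourier weights are rebuilt at each step from the small divisors that actually occur.
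\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

We study the Kirchhoff string with fixed ends,
\begin{equation}\label{K}
\pa_{tt}u-\Big(1+\int_0^\pi|\pa_xu|^2dx\Big)\pa_{xx}u=0,\qquad u(t,0)=u(t,\pi)=0 .
\end{equation}
Data in $H^{3/2}\times H^{1/2}$ have a unique local solution, continuous with values in that space \cite{AP}. Analytic data have a global solution \cite{Be}. Whether all small Sobolev or Gevrey data have a global solution is a long-standing question. Here we obtain global existence, and stability for all time, for most of them.

Write $u=\sqrt{2/\pi}\sum_{k\ge1}u_k\sin kx$, expand $v=\pa_tu$ in the same way, and let $I_k=(ku_k^2+k^{-1}v_k^2)/2$ be the linear actions. For a positive nondecreasing sequence $w=(w_k)$, let $\mc H_w$ be the Hilbert space with norm
\[
\|(u,v)\|_w^2=\sum_{k\ge1}w_k(k^3u_k^2+kv_k^2),
\]
and let $B_w(\e)$ be its open ball of radius $\e$. Let $\mu_g$ be the Gaussian measure on $\mc H_w$ with formal density proportional to $\exp(-\sum k^2w_k(k^3u_k^2+kv_k^2))$, and let $\mu$ be $\mu_g$ conditioned on $B_w(1)$. The weight $w_k=k^{2s-2}$ gives $H^{s+\frac12}\times H^{s-\frac12}$. The weight $w_k=e^{2\varrho k^\vartheta}$, with $\varrho>0$ and $0<\vartheta\le1$, gives the Gevrey and analytic spaces. In both cases $\mu$ is the measure used by Liu and Xiang \cite{LX}.

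\begin{theorem}\label{th1}
There are absolute constants $s_0$ and $\e_0>0$ with the following property. Let $s\ge s_0$, $w_k=k^{2s-2}$ and $0<\e\le\e_0$. There is a Borel set $\mc V_\e\subset B_w(\e)$ with
\begin{equation}\label{meas}
\mu\big(\e(u,v)\in\mc V_\e\big)\ge1-\e^{1/11},
\end{equation}
such that for every datum in $\mc V_\e$ the solution of \eqref{K} belongs to $C(\mb R;\mc H_w)$ and satisfies
\begin{equation}\label{stab}
|I_k(t)-I_k(0)|\le\e I_k(0)\qquad\text{for all } t\in\mb R,\ k\ge1 .
\end{equation}
Moreover, there are a continuous injective map $\mc U:\mb T^{\mb N}\to\mc H_w$ and rationally independent frequencies $\Omega=(\Omega_k)_{k\ge1}$ such that $(u,v)(t)=\mc U(\Omega t)$.
\end{theorem}

Here $\mb T^{\mb N}$ carries the product topology. It follows from \eqref{stab} that, for all $t\in\mb R$,
\[
\|u(t)\|_{s+\frac12}^2+\|v(t)\|_{s-\frac12}^2\le(1+\e)\e^2,\qquad \sum_kk^{2s}|I_k(t)-I_k(0)|\le\e^3 .
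\]
The data have almost surely only finite Sobolev regularity, so the actions on these tori decay polynomially. The same proof covers every faster decay.

\begin{theorem}\label{th2}
Let $m_0=10^{14}$, and let $w$ be nondecreasing with $c_w:=\inf_kw_kk^{-m_0}>0$. Then the conclusions of Theorem \ref{th1} hold in $\mc H_w$, with $\e_0$ depending only on $\min(c_w,1)$. In particular they hold in all Gevrey and analytic spaces.
\end{theorem}

Theorem \ref{th1} is a special case, with $s_0=10^{14}$. We have not tried to make this number small. We do not claim that $\mc V_\e$ is open. The problem of global existence for \emph{all} small data is not settled here, and neither is the case of low regularity.

The closest earlier result is that of Liu and Xiang \cite{LX}. Using rational normal forms in the spirit of \cite{BFG}, they proved existence and stability on an open set of measure at least $1-\e^{1/14}$, for $|t|\le\e^{-r}$ and $s$ above a threshold of order $r^2$. In Gevrey and analytic spaces they reached the time $\exp(c|\ln\e|^2/\ln|\ln\e|)$, with measure at least $1-\e^{1/15}$. Our theorems replace both times by $+\infty$, at one fixed regularity. On tori of any dimension, Baldi and Haus had obtained the time $\e^{-4}$ for all small data and $\e^{-6}$ for nonresonant data \cite{BH20,BH22}.

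Global solutions outside the analytic class were known for quasi-analytic data \cite{Ni} and for data with long spectral gaps, see \cite{GG08}. Quasi-periodic solutions were constructed for the forced equation \cite{Mo}. Recent global results \cite{BHMP,CKV} concern the Kirchhoff--Pohozaev equation, which has additional conservation laws. In the opposite direction, \cite{GG26} gives blow-up for a forced equation with a specially designed nonlinearity.

For Schr\"odinger equations with a convolution potential as external parameter, full dimensional tori go back to Bourgain \cite{Bo}. See \cite{BMP} for a construction uniform in the dimension, \cite{Co} for the decay $e^{-(\ln k)^\sigma}$ with $\sigma>2$, and \cite{BCGP} for sets of Gevrey data of asymptotically full measure. Without external parameters, infinite dimensional tori were found in \cite{BGR} and full dimensional ones in \cite{BP}. Their amplitudes decay extremely fast, and stability of typical data for all time is described as open in \cite{BP}. The case of polynomial decay is Kuksin's Problem 7.1 in \cite{Ku}. Tong and Li \cite{TL} showed that a Diophantine condition of Bourgain's type does not ensure persistence in that case. Theorem \ref{th1} gives a positive answer for typical tori of the particular equation \eqref{K}.

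We take from \cite{BH20,LX} the diagonalization of the principal part, the change of time and the reversible structure. The use of amplitudes as parameters goes back to \cite{KP}. The proof rests on three further points.

{\bf (i) The Fourier weights.} For polynomial decay, the natural Fourier weight is $\prod_k(1+k)^{M|\nu_k|}$. The usual small divisor bounds have the same form, so each KAM step would lower $M$ by a fixed amount. We never lower $M$. At each step we lower the weight only on the vectors $\nu$ that are resonant for the given datum, and then pass to the largest submultiplicative minorant. Given the previous steps, any one vector is resonant with small probability. This keeps a fractional power of the inverse weight summable through all steps. Fractional moments are borrowed from localization theory \cite{AM}, and are used for one normal form step in \cite{TL}. Fourier algebras adapted to a single frequency appear in \cite{WY}.

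{\bf (ii) The high modes.} A mode of very small amplitude cannot move a divisor. Terms containing three such modes are not eliminated: they become small when the domain shrinks, much as in \cite{BG}. Resonant terms containing two modes of very large index are treated by shrinking the corresponding radii slightly faster.

{\bf (iii) The twist.} As stressed in \cite{BP}, the derivative of the frequency map must be close to the identity in an operator norm, and entrywise bounds are not enough. We obtain this from the Cauchy estimate, by working on polydiscs with radii proportional to $k^{-3/4}$. The vector field is controlled there if we let it lose half a time derivative. The generators of the transformations gain that half derivative.

Section \ref{s2} introduces the norms and removes the nonresonant cubic terms. Section \ref{s3} constructs the weights and solves the homological equation. Section \ref{s4} contains the iteration, for finitely many modes and uniformly in their number. In Section \ref{s5} we estimate the measure and let the number of modes tend to infinity.

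\section{Resonant normal form}\label{s2}

The space spanned by the first $d$ modes is invariant under \eqref{K}, and we work in it until Section \ref{s52}. The letter $C$ denotes absolute constants, and $\e$ is smaller than an absolute constant. In particular, neither depends on $d$.

Fix numbers $\sigma_1\ge\sigma_2\ge\dots>0$ with $\sigma_k\le\e^2k^{-m_0}$. Write the initial datum as
\begin{equation}\label{data}
k^{3/2}u_k(0)=2\sqrt{\zeta_k}\cos\psi_k,\qquad k^{1/2}v_k(0)=-2\sqrt{\zeta_k}\sin\psi_k ,
\end{equation}
so that $\zeta_k=k^2I_k(0)/2$. The phases $\psi_k$ are arbitrary and fixed. The parameter $\zeta$ ranges over the box $\mc C_0=\prod_{k\le d}[0,k^2\sigma_k]$.

Put
\[
c=\Big(1+\sum k^2u_k^2\Big)^{1/2},\qquad d\tau=c\,dt,\qquad z_k=\frac{\sqrt k}2\Big(\sqrt c\,ku_k-\frac{\ii v_k}{\sqrt c}\Big),
\]
and $Z_k=z_k^2=y_ke^{\ii\theta_k}$. A prime denotes $d/d\tau$. From $\ddot u_k=-c^2k^2u_k$ and $c\dot c=-2\sum\operatorname{Im}Z_k$ we get
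\begin{equation}\label{zeq}
z_k'=\ii kz_k+b\bar z_k,\qquad b=\frac{c'}{2c}=-F\Sigma,\qquad F=c^{-3},\qquad \Sigma=\sum_jy_j\sin\theta_j .
\end{equation}
Here $c$ is the analytic function of $E=2\sum_jy_j(1+\cos\theta_j)/j$ determined by $c^3-c=E$ and $c(0)=1$. We record the original time in the real variable $\theta_0=\e^2t$. The system is then the vector field $X$ given by
\begin{equation}\label{sys}
\theta_k'=2k-2b\sin\theta_k,\qquad y_k'=2by_k\cos\theta_k,\qquad \theta_0'=\e^2/c .
\end{equation}
No function below depends on $\theta_0$, and we set $y_0=0$.

\subsection{Vector fields}

Let $a_0=1$ and $a_k=k^{-3/4}$ for $k\ge1$. For tangent vectors put
\[
|y|_a=\max_k|y_k|/a_k,\qquad |(\theta,y)|_r=\max\{|\theta|_\infty,\ |y|_a/r\}.
\]
For $\nu\in\mb Z^d$ put $|\nu|=\sum|\nu_k|$, $\mm(\nu)=\sum k\nu_k$ and $\langle\nu\rangle=1+|\mm(\nu)|$. A \emph{weight} is an even function $W:\mb Z^d\to[1,\infty)$ with $W(0)=1$ and $W(\nu+\nu')\le W(\nu)W(\nu')$.

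Let $D=D(\xi,R)$ be the closed complex polydisc with real centre $\xi$ and radii $R_k$. For $g=\sum g_\alpha(y-\xi)^\alpha$ put $|g|_D=\sum|g_\alpha|R^\alpha$. This is an algebra norm, and $|g|_{D'}\le|g|_D$ if $D'\subset D$. For $f=\sum f_\nu(y)e^{\ii\nu\cdot\theta}$ put
\[
\|f\|^\pm_{D,W,\lambda}=\sum_\nu|f_\nu|_D\,W(\nu)\,e^{\lambda|\nu|}\langle\nu\rangle^{\pm1/2}.
\]
Since $\langle\nu+\nu'\rangle\le\langle\nu\rangle\langle\nu'\rangle$, we have
\begin{equation}\label{alg}
\|fg\|^\pm\le\|f\|^+\|g\|^\pm .
\end{equation}
For a vector field $Y$, and $r>0$ with $ra_k\le R_k$ for all $k$, put
\[
\|Y\|^\pm_{D,W,\lambda,r}=\max\Big\{\max_{0\le k\le d}\frac{\|Y^{\theta_k}\|^\pm}{a_k},\ \max_{1\le k\le d}\frac{\|Y^{y_k}\|^\pm}{ra_k}\Big\}.
\]

We call $Y$ \emph{reversible} if its $\theta$-components are even and its $y$-components are odd in $\theta$. The average of a reversible field has no $y$-components.

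Let $\mc F$ be the algebra of functions $f$ such that each $f_\nu$ is divisible by $\prod_jy_j^{|\nu_j|}$, among functions holomorphic in the interior of $D$. We call $Y$ \emph{admissible} if, acting as a derivation, it maps $\theta_0$, $y_k$, $Z_k$ and $\bar Z_k=y_ke^{-\ii\theta_k}$ into $\mc F$.

\begin{lemma}\label{adm}
Admissibility is preserved by commutators, Fourier projections, multiplication by functions of $y$, restriction and convergent sums. The field $f\pa_{\theta_k}$ is admissible if $f\in\mc F$. If $Y$ is admissible, then $Y_\nu^{\theta_0}$, $Y_\nu^{y_k}$ and $y_kY_\nu^{\theta_k}$ are divisible by $\prod_jy_j^{|\nu_j|}$, and $Y^{y_k}$ is divisible by $y_k$.
\end{lemma}

\begin{proof}
Each Fourier term of an element of $\mc F$ is a function of $y$ times a monomial in the $Z_j,\bar Z_j$. Hence admissible fields map $\mc F$ into itself, which gives the statement on commutators. The other stability properties are immediate.

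The coefficient of $Y(y_ke^{\pm\ii\theta_k})$ at $\nu\pm e_k$ is $Y_\nu^{y_k}\pm\ii y_kY_\nu^{\theta_k}$. Choose the sign so that $|\nu_k\pm1|>|\nu_k|$. Together with $Y^{y_k}\in\mc F$, this gives the divisibility statements.
\end{proof}

We say that a map $\Phi$ is \emph{$(e,r)$-close to the identity} if, at the real points of its domain,
\[
|\Phi-\mathrm{id}|_r\le e,\qquad \|D\Phi-I\|_r\le e,\qquad |y_k\circ\Phi-y_k|\le e|y_k|\quad\text{for all }k .
\]
Here $\|\cdot\|_r$ is the operator norm for $|\cdot|_r$. We write $\ad_\chi Y=[\chi,Y]$. Then $e^{\ad_\chi}Y$ is the pull-back of $Y$ by the time one map of $\chi$.

\begin{lemma}\label{lie}
Let $ra_k\le R_k$, $\lambda\ge1$ and $0<\kappa\le1$. Take the norms of $\chi$ and $Y$ with the parameters $(D(\xi,4R),W,\lambda+\kappa,r)$, and put $e=\|\chi\|^+$. Then
\[
\frac1{m!}\|\ad_\chi^mY\|^-_{D(\xi,2R),W,\lambda,r}\le(Ce/\kappa)^m\|Y\|^- .
\]
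If $\chi$ is real and admissible and $e$ is small, its time $\pm1$ maps are defined for real $y\in D(\xi,2R)$ and are $(Ce,r)$-close to the identity.
\end{lemma}

\begin{proof}
The operators $\pa_{\theta_j}$ and $R_j\pa_{y_j}$ multiply the majorant of the term $(\nu,\alpha)$ by at most $|\nu_j|$ and $\alpha_j$. Reduce the radii by $2R/m$ and the width by $\kappa/m$. By \eqref{alg} and $ra_j\le R_j$, one commutator then costs a factor $Cme/\kappa$. Doing this $m$ times gives the first estimate, because $m^m\le C^mm!$.

The same Cauchy estimates give $|\chi|_r+\|D\chi\|_r\le Ce$ at real points with $y\in D(\xi,\frac72R)$. On $D(\xi,3R)$ we also have $|\chi^{y_k}|\le Ce|y_k|$. Indeed, this is clear if $|y_k|\ge R_k/4$. Otherwise it follows from $|\pa_{y_k}\chi^{y_k}|\le Ce$ and the vanishing of $\chi^{y_k}$ at $y_k=0$. Gronwall's inequality finishes the proof.
\end{proof}

\subsection{Resonant normal form theorem}

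Put $r_0=8\e^2$ and $\lambda_*=10^{-3}|\ln\e|$.

\begin{theorem}\label{rnf}
There is a change of variables $\Phi_{-1}$, defined for real $y\in D(0,2r_0a)$, such that
\[
\Phi_{-1}^*X=\e^2\pa_{\theta_0}+\sum_{k\ge1}(2k+y_k)\pa_{\theta_k}+P,\qquad \|P\|^-_{D(0,2r_0a),1,\lambda_*,r_0}\le\e^{3.99}.
\]
This field is real, reversible and admissible. Both $\Phi_{-1}$ and its inverse are $(\e^{1.99},r_0)$-close to the identity.
\end{theorem}

\begin{proof}
Define
\[
S_k=\sum_{j\ne k}\frac{Z_j}{4(k-j)}-\sum_j\frac{\bar Z_j}{4(k+j)},\qquad T_k=\sum_{j\ne k}\frac{y_j}{4(k-j)}-\sum_j\frac{y_j}{4(k+j)},
\]
and put $\tilde z_k=z_k+FS_k\bar z_k=z_k(1+\Gamma_k)$, where $\Gamma_k=FS_ke^{-\ii\theta_k}$. We have
\[
Z_j'=2\ii jZ_j+2by_j,\qquad F'=-6bF,\qquad b=\tfrac\ii2F\sum_j(Z_j-\bar Z_j).
\]
Therefore $b+(FS_k)'-2\ii kFS_k=\frac\ii2FZ_k+bF(2T_k-6S_k)$. By \eqref{zeq}, $\tilde z_k'=(\ii k+G_k)\tilde z_k$ with
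\begin{equation}\label{G}
G_k=\frac{\frac\ii2Fy_k-F^2\Sigma\big((2T_k-6S_k)e^{-\ii\theta_k}+S_k\big)}{1+\Gamma_k}.
\end{equation}

{\bf Step 1: Estimates in the old variables.} Take norms with the parameters $(D(0,4r_0a),1,\lambda_*+1)$, and put $\Lambda=e^{\lambda_*+1}\le C\e^{-0.001}$. We use the elementary bound
\begin{equation}\label{conv}
\sum_{j\ge1}j^{-3/4}(1+|j-m|)^{-1/2}\le C(1+|m|)^{-1/4},\qquad m\in\mb Z .
\end{equation}
Since $\|E\|^+\le C\e^2\Lambda\sum j^{-5/4}$, we have $\|F-1\|^++\|c^{-1}-1\|^+\le C\e^2\Lambda$. By \eqref{conv} we also have
\[
\|\Gamma_k\|^+\le C\e^2\Lambda^2,\qquad \|\Sigma e^{\ii\nu\cdot\theta}\|^-\le C\e^2\Lambda^{1+|\nu|}\langle\nu\rangle^{-1/4}.
\]
The last bound shows that $\|\Sigma S_k\|^-$, $\|\Sigma S_ke^{-\ii\theta_k}\|^-$ and $\|\Sigma T_ke^{-\ii\theta_k}\|^-$ are at most $C\e^4\Lambda^3$ times
\[
\sum_j\frac{j^{-1}}{1+|j-k|},\qquad \sum_j\frac{j^{-3/4}}{(1+|j-k|)^{5/4}},\qquad k^{-1/4}\sum_j\frac{j^{-3/4}}{1+|j-k|},
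\]
respectively. Each of these three expressions is at most $Ca_k$. By \eqref{G} and \eqref{alg},
\begin{equation}\label{Gest}
\|G_k-\tfrac\ii2y_k\|^-\le C\e^4\Lambda^3a_k .
\end{equation}

{\bf Step 2: Inversion.} The new variables are
\[
\tilde\theta_k=\theta_k+2\operatorname{Im}\ln(1+\Gamma_k),\qquad \tilde y_k=y_k\exp\big(2\operatorname{Re}\ln(1+\Gamma_k)\big),
\]
with $\theta_0$ unchanged. Real and imaginary parts are extended analytically from real arguments. By the Cauchy estimate, this map is $(C\e^2\Lambda^2,r_0)$-close to the identity for $y\in D(0,3r_0a)$.

Look for its inverse in the form $(\theta_k+f_k,\,y_ke^{g_k})$, with $\|f_k\|^+,\|g_k\|^+\le\frac12$ for the parameters $(D(0,2r_0a),1,\lambda_*)$. Composition with such a map multiplies $y^\alpha e^{\ii\nu\cdot\theta}$ by a function of $+$ norm at most $e^{(|\alpha|+|\nu|)/2}$. It is therefore bounded, with norm at most one, from the norms of Step 1 to the present ones. The equations
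\[
g_k+\ii f_k=-2\ln(1+\Gamma_k)(\theta+f,ye^g)
\]
define an analytic map of this ball into a ball of radius $C\e^2\Lambda^2$. This map is a contraction, and its fixed point gives $\Phi_{-1}$.

We have $\tilde\theta_k'=2k+2\operatorname{Im}G_k$, $\tilde y_k'=2\tilde y_k\operatorname{Re}G_k$ and $\theta_0'=\e^2/c$. The bound on $P$ now follows from \eqref{Gest}, from $\|y_k(e^{g_k}-1)\|^+\le C\e^4\Lambda^2a_k$ and from the bound on $c^{-1}-1$.

{\bf Step 3: Structure.} The map $z\mapsto\tilde z$ commutes with complex conjugation, so the new field is reversible. The map is also real analytic near $0$, tangent to the identity, and commutes with every sign change $z_j\mapsto-z_j$. Hence near the origin the new field sends $\theta_0,y_k,Z_k,\bar Z_k$ to power series in the $y_j,Z_j,\bar Z_j$. This proves admissibility.
\end{proof}

\section{Small divisors and Fourier weights}\label{s3}

\subsection{Scales and cells}

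Starting from $\rho_0=\e^{0.39}$ and $\delta_0=r_0$, define
\begin{gather*}
\rho_{n+1}=\rho_n^{1.02},\qquad \delta_{n+1}=\rho_n\delta_n,\qquad r_{n+1}=\rho_n^{1.105}r_n,\qquad \eta_n=\rho_n^5\delta_n,\\
K_n=\rho_n^{-10^{-7}},\qquad J_n=K_n^3,\qquad L_n=\rho_n^{-10^{-11}},\\
\lambda_n=1+2^{-n},\qquad q_n=(1-2^{-n-1})/100 .
\end{gather*}
By induction,
\begin{equation}\label{scales}
\eta_{n+1}=\rho_n^{1.1}\eta_n,\qquad \eta_n\le\rho_n^{-1/4}r_n,\qquad \delta_n\ge\rho_n^{50}.
\end{equation}
For small $\e$, a factor $C2^n$ is absorbed by any fixed power of $\rho_n$, uniformly in $n$. We use this without comment.

The radii are $R_k^0=\delta_0a_k$ and
\[
R_k^{n+1}=\rho_nR_k^n\quad\text{if }k\le K_n,\qquad R_k^{n+1}=\rho_n^{1.105}R_k^n\quad\text{if }k>K_n .
\]
Thus $r_na_k\le R_k^n\le\delta_na_k$. Since $\prod_{i\le m}\rho_i\ge\rho_m^{51}$, the product of the $\rho_m^{0.105}$ over all $m$ with $K_m<k$ is at least $k^{-6\cdot10^7}$. Hence $R_k^n\ge\delta_nk^{-10^8}$. Using $L_n^{-m_0/2}=\rho_n^{500}$ and \eqref{scales}, we obtain
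\begin{equation}\label{dich}
\begin{aligned}
&R_k^m\ge\rho_n^{0.001}\delta_m\ \text{ for all }m,&&\text{if }k\le L_n,\\
&k^2\sigma_k\le\rho_nR_k^{n+1},&&\text{if }k>L_n .
\end{aligned}
\end{equation}

The only cell of level $0$ is $\mc C_0$. For $n\ge1$, the cells of level $n$ are the boxes obtained by bisecting the $k$-th side of $\mc C_0$ repeatedly, until its length is at most $\rho_n^{0.002}\delta_na_k$. These partitions are nested. The $k$-th side of a cell of level $n$ has length at least $\min\{\sigma_k,\frac12\rho_n^{0.002}\delta_na_k\}$.

\begin{definition}\label{nf}
A \emph{normal form of level $n$} on a cell $\mc C$ of level $n$ consists of a polydisc $D_n=D(\xi^n,R^n)$, a weight $W_n$, a field $X_n=\omega^n(y)\cdot\pa_\theta+P_n$ and a smooth map $\Xi_n=(\theta^n,y^n)$ defined on $\mc C$, with the following properties.
\begin{enumerate}[(A)]
\item $X_n$ is real, reversible and admissible, $P_n$ has zero average, and $\|P_n\|^-_{D_n,W_n,\lambda_n,r_n}\le\eta_n$.
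\item For $0\le k\le d$,
\[
|\omega_k^n-2k|_{D_n}\le q_n,\qquad \sum_ja_j\,|\pa_{y_j}(\omega_k^n-y_k)|_{D_n}\le q_na_k .
\]
\item $W_n$ depends only on $(\nu_k)_{k\le J_n}$, it is at most $\prod_{k\le J_n}(1+k)^{600|\nu_k|}$, and
\[
\sum_{\supp\nu\subset[1,J_n]}W_n(\nu)^{-1/300}\le\prod_{m<n}\frac1{1-2^{-m-2}}\prod_{k\le J_n}\Big(1+\frac2{k(k+2)}\Big).
\]
\item $0\le\xi_k^n\le2k^2\sigma_k$. For $\zeta\in\mc C$ and $e\in\mb R^d$,
\begin{gather*}
y^n(\zeta)\in D(\xi^n,R^n/4),\qquad |y_k^n(\zeta)-\zeta_k|\le q_n\zeta_k,\\
|D\Xi_n(\zeta)e-(0,e)|_{r_n}\le q_n|e|_a/r_n .
\end{gather*}
\end{enumerate}
\end{definition}

The right side in (C) is less than $10$. The point $\Xi_n(\zeta)$ will be the initial datum written in the $n$-th coordinates. The field $X_n$ and the weight $W_n$ depend on the cell, but not on the point of the cell.

\subsection{Resonances and the new weight}

Fix a normal form of level $n$ on $\mc C$, and drop the index $n$ from $\rho_n,K_n,L_n$. Call $k$ \emph{high} if $\sigma_k<\rho^{-1/4}\delta_{n+1}$, and \emph{low} otherwise. Low indices precede high ones, and by \eqref{dich} every $k>L$ is high. Put $h(\nu)=\sum_{k\text{ high}}|\nu_k|$.

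Let $\mc C'\subset\mc C$ be a cell of level $n+1$. Let $\xi$ be the value of $y^n$ at its centre, and put $\gamma=20K\delta_{n+1}$. Define
\begin{align*}
\mc R&=\{\nu:\ 0<|\nu|\le K,\ |\nu\cdot\omega^n(\xi)|<\gamma\},\\
\mc R^*&=\{\nu\in\mc R:\ h(\nu)\le2,\ \supp\nu\subset[1,J_n]\}.
\end{align*}
We call $\mc C'$ \emph{good} if
\begin{equation}\label{good}
\sum_{\nu\in\mc R^*}\big(\rho^3W_n(\nu)\big)^{-1/300}\le2^{-n-2}.
\end{equation}
This is the only nonresonance condition in the paper. It allows small divisors, provided they belong to vectors of large weight.

\begin{lemma}\label{weight}
If $\mc C'$ is good, there is a weight $W_{n+1}$ satisfying (C) at level $n+1$ such that
\[
W_{n+1}(\nu)\le\rho^{-0.001h(\nu)}W_n(\nu)\quad\text{for all }\nu,
\]
with an additional factor $\rho^3$ on the right if $\nu\in\mc R^*$.
\end{lemma}

\begin{proof}
Define
\[
\widetilde W(\nu)=\inf\Big\{W_n(\nu^0)\prod_{i=1}^m\rho^3W_n(\nu^i):\ m\ge0,\ \nu=\nu^0+\dots+\nu^m,\ \nu^1,\dots,\nu^m\in\mc R^*\Big\}.
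\]
By \eqref{good}, each factor $\rho^3W_n(\nu^i)$ is at least $1$. Also $\mc R^*=-\mc R^*$, and two decompositions can be added. Hence $\widetilde W$ is a weight. It depends only on $(\nu_k)_{k\le J_n}$. It satisfies $\widetilde W\le W_n$ everywhere and $\widetilde W\le\rho^3W_n$ on $\mc R^*$. Summing over all decompositions, with $\nu$ supported in $[1,J_n]$, gives
\[
\sum_\nu\widetilde W(\nu)^{-1/300}\le\sum_\nu W_n(\nu)^{-1/300}\sum_{m\ge0}2^{-(n+2)m}.
\]
Now put $W_{n+1}(\nu)=\widetilde W(\nu)\prod_{J_n<k\le J_{n+1}}(1+k)^{600|\nu_k|}$. Property (C) follows from $\sum_{l\in\mb Z}(1+k)^{-2|l|}=1+\frac2{k(k+2)}$. The new indices are high and $(1+J_{n+1})^{600}\le\rho^{-0.001}$, which gives the stated bounds.
\end{proof}

Assume from now on that $\mc C'$ is good. Put $D'=D(\xi,4R^{n+1})$, which is contained in $D_n$ by (D). Abbreviate
\[
\|\cdot\|_*^\pm=\|\cdot\|^\pm_{D',\,W_{n+1},\,\lambda_{n+1}+2^{-n-2},\,r_{n+1}}.
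\]
Split $P_n=P'+P''$, where $P'$ consists of the modes with $0<|\nu|\le K$ and $\nu\notin\mc R$. The next lemma says that the terms we cannot eliminate are already small enough.

\begin{lemma}\label{split}
We have $\|P_n\|_*^-\le\rho^{-1.105}\eta_n$ and $\|P''\|_*^-\le\eta_{n+1}/2$.
\end{lemma}

\begin{proof}
Let $k$ be high. Both $\xi_k^n$ and $\xi_k$ lie in $[0,2k^2\sigma_k]$. If $k\le L$, then \eqref{dich} gives $2k^2\sigma_k\le2L^2\rho^{0.749}R_k^n$. If $k>L$, it gives $2k^2\sigma_k\le2\rho R_k^{n+1}$. Consequently:
\begin{itemize}
\item the $k$-th disc of $D_n$ contains $\{|y_k|\le R_k^n/2\}$;
\item the $k$-th disc of $D'$ is contained in $\{|y_k|\le\rho^{0.748}R_k^n/2\}$;
\item if $k>K$, the factor $\rho^{0.748}$ can be replaced by $10\rho^{1.105}$.
\end{itemize}
Expand a function $g$ about $0$ in the high variables. If $g$ is divisible by a monomial of degree $m$ in them, we get
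\[
|g|_{D'}\le\rho^{0.748m}|g|_{D_n}.
\]
The factor is $(10\rho^{1.105})^m$ if this monomial involves only indices above $K$.

By Lemma \ref{adm}, for the mode $\nu$ of $P_n$ we may take $m=h(\nu)$ in the $y$-components and $m=(h(\nu)-1)_+$ in the $\theta$-components. Passing from $r_n$ to $r_{n+1}$ costs $\rho^{-1.105}$ in the $y$-components. By Lemma \ref{weight}, the contribution of this mode to the norm is therefore multiplied by at most
\begin{equation}\label{fac}
\rho^{0.748(h-1)_+-0.001h}\ \text{ in the $\theta$-components},\qquad \rho^{0.747h-1.105}\ \text{ in the $y$-components},
\end{equation}
where $h=h(\nu)$. Both numbers are at most $\rho^{-1.105}$, which proves the first bound.

The modes of $P''$ are of four kinds.
\begin{enumerate}[(1)]
\item $|\nu|>K$. The loss of width gives a further factor $\exp(-2^{-n-2}K)\le\rho^3$.
\item $\nu\in\mc R^*$. Lemma \ref{weight} gives a further factor $\rho^3$.
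\item $h(\nu)\ge3$. Both numbers in \eqref{fac} are at most $\rho^{1.136}$.
\item $\nu\in\mc R\setminus\mc R^*$ and $h(\nu)\le2$. By (B), $|\mm(\nu)|\le K$. The support of $\nu$ contains an index above $K^3$. It must contain a second index above $K$, for otherwise $|\mm(\nu)|\ge K^3-K^2$. Thus $h(\nu)=2$, and both high indices exceed $K$. The two factors become $10\rho^{1.105-0.002}$ and $100\rho^{2.21-0.002-1.105}$.
\end{enumerate}
In every case the total factor is at most $100\rho^{1.103}\le\frac12\rho^{1.1}$. By \eqref{scales} this proves the second bound.
\end{proof}

\subsection{The homological equation}

\begin{lemma}\label{hom}
There is a real admissible field $\chi$, with odd $\theta$-components and even $y$-components, such that
\[
[\chi,\omega^n\cdot\pa_\theta]+P'=0,\qquad \|\chi\|_*^+\le C\rho^{2.895}.
\]
\end{lemma}

\begin{proof}
For the modes $\nu$ of $P'$ put
\[
\chi_\nu^{y_k}=\frac{P_\nu'^{\,y_k}}{\ii\nu\cdot\omega^n},\qquad \chi_\nu^{\theta_k}=\frac{P_\nu'^{\,\theta_k}+\sum_j\pa_{y_j}\omega_k^n\,\chi_\nu^{y_j}}{\ii\nu\cdot\omega^n}.
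\]
This solves the equation and has the stated parities. It is admissible by Lemma \ref{adm}.

By (B), $|\nu\cdot\omega^n-\nu\cdot\omega^n(\xi)|_{D'}\le5K\delta_{n+1}\le\gamma/2$. A Neumann series gives
\[
|1/(\nu\cdot\omega^n)|_{D'}\le2/|\nu\cdot\omega^n(\xi)|\le2/\gamma .
\]
Again by (B), $\langle\nu\rangle\le1+K+|\nu\cdot\omega^n(\xi)|$. Hence
\[
\langle\nu\rangle\,|1/(\nu\cdot\omega^n)|_{D'}\le2/\delta_{n+1}.
\]
The factor $\langle\nu\rangle$ converts the $-$ norm into the $+$ norm. Thus the terms divided once are bounded by $2\|P'\|_*^-/\delta_{n+1}$. By (B), the term containing $\pa_{y_j}\omega_k^n$ has an additional factor $Cr_{n+1}/\gamma\le C$. Finally, Lemma \ref{split} gives $\|P'\|_*^-/\delta_{n+1}\le\rho^{5-1.105-1}$.
\end{proof}

\section{The KAM theorem}\label{s4}

We say that $\zeta\in\mc C_0$ is \emph{good} if, for every $n\ge1$, it lies in a good cell of level $n$ of the construction below. We ignore the null set formed by the faces of the cells.

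\begin{theorem}\label{kam}
Let $\zeta$ be good. There are $\omega,\phi^0\in\mb R^{d+1}$, and functions $f_k,g_k$ of $(\phi_1,\dots,\phi_d)\in\mb T^d$, such that the solution of \eqref{sys} with datum \eqref{data} is
\[
\theta=\phi+f(\phi),\qquad y=g(\phi),\qquad \phi=\phi^0+\omega\tau .
\]
Moreover:
\begin{enumerate}[(i)]
\item $|g_k-\zeta_k|\le C\e^{1.12}\zeta_k$, $|f_k|\le1$, $|\omega_k-2k|\le1$, and $f$ is $\frac12$-Lipschitz for the sup norm.
\item For every $k$ and $\epsilon'>0$ there is $J$, independent of $d$, such that $f_k$ and $g_k$ are uniformly within $\epsilon'$ of $2$-Lipschitz functions of $\phi_1,\dots,\phi_J$.
\item For every finitely supported integer vector $\nu=(\nu_k)_{k\ge1}\ne0$ there is $c(\nu)>0$, independent of $d$, such that $|\nu\cdot\omega|\ge c(\nu)$ whenever $\supp\nu\subset[1,d]$.
\end{enumerate}
\end{theorem}

\begin{lemma}[Iterative Lemma]\label{iter}
Let $\mc C$ carry a normal form of level $n$, and let $\mc C'\subset\mc C$ be a good cell of level $n+1$. Then $\mc C'$ carries a normal form of level $n+1$ with
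\[
X_{n+1}=\Phi_n^*X_n,\qquad \Xi_{n+1}=\Phi_n^{-1}\circ\Xi_n,\qquad |\omega_k^{n+1}-\omega_k^n|_{D_{n+1}}\le\rho_n^{0.4}r_{n+1}.
\]
Here $\Phi_n$ is the time one map of a real admissible field. It sends real points with $y\in D_{n+1}$ to real points with $y\in D_n$. Both $\Phi_n$ and its inverse are $(e_n,r_{n+1})$-close to the identity, where $e_n=C\rho_n^{2.895}$.
\end{lemma}

\begin{proof}
Put $\xi^{n+1}=\xi$, and take $W_{n+1}$ from Lemma \ref{weight}, so that (C) holds. Let $\Phi_n$ be the time one map of the field $\chi$ in Lemma \ref{hom}. Its properties follow from Lemma \ref{lie}. It commutes with $\theta\mapsto-\theta$, so $\Phi_n^*X_n$ is reversible. We have
\[
\Phi_n^*X_n=\omega^n\cdot\pa_\theta+P''+Q,\qquad Q=\sum_{m\ge1}\frac{\ad_\chi^mP_n}{m!}-\sum_{m\ge1}\frac{\ad_\chi^mP'}{(m+1)!},
\]
and this field is admissible by Lemma \ref{adm}. By Lemmas \ref{lie}, \ref{split}, \ref{hom} and \eqref{scales},
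\begin{equation}\label{Q}
\|Q\|^-_{D(\xi,2R^{n+1}),W_{n+1},\lambda_{n+1},r_{n+1}}\le C2^n\rho^{1.79}\eta_n\le\min\big\{\tfrac12\eta_{n+1},\ \rho^{0.4}r_{n+1}\big\}.
\end{equation}
For the last bound we used $1.79-0.25-1.105>0.4$.

The average $Q_0$ has only $\theta$-components. Put $\omega^{n+1}=\omega^n+Q_0^\theta$ and $P_{n+1}=P''+Q-Q_0$. Then (A) follows from \eqref{Q} and Lemma \ref{split}. Since $R_j^{n+1}\ge r_{n+1}a_j$, the Cauchy estimate and \eqref{Q} give
\[
\sum_ja_j|\pa_{y_j}Q_0^{\theta_k}|_{D_{n+1}}\le r_{n+1}^{-1}|Q_0^{\theta_k}|_{D(\xi,2R^{n+1})}\le\rho^{0.4}a_k .
\]
As $\rho^{0.4}\le q_{n+1}-q_n$, this proves (B).

It remains to check (D). Let $\zeta\in\mc C'$. By (D) at level $n$,
\[
|y_k^n(\zeta)-\xi_k|\le2\rho^{0.002}\delta_{n+1}\quad\text{and}\quad|y_k^n(\zeta)-\xi_k|\le2k^2\sigma_k .
\]
Use the first bound for $k\le L$ and the second for $k>L$. By \eqref{dich}, $y^n(\zeta)\in D(\xi,R^{n+1}/8)$. The map $\Phi_n^{-1}$ moves $y_k$ by at most $e_nr_{n+1}a_k\le R_k^{n+1}/8$. The last inequality in (D) stays true when $r_n$ is replaced by the smaller number $r_{n+1}$. Composition with $\Phi_n^{-1}$ then increases the constant $q_n$ in the last two inequalities by at most $2e_n\le q_{n+1}-q_n$.
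\end{proof}

\begin{proof}[Proof of Theorem \ref{kam}]
{\bf Step 1: The normal form of level $0$.} Take $\xi^0=0$, $W_0=\prod_{k\le J_0}(1+k)^{600|\nu_k|}$ and $X_0=\Phi_{-1}^*X$, and include the average of $P$ in $\omega^0$. We have $W_0e^{2|\nu|}\le e^{\lambda_*|\nu|}$ and $\eta_0=8\e^{3.95}$. So Theorem \ref{rnf} and the Cauchy estimate give (A) and (B), while (C) is clear.

At time zero,
\[
z_k=\sqrt{\zeta_k}\,\big(c^{1/2}\cos\psi_k+\ii c^{-1/2}\sin\psi_k\big),\qquad c^2=1+4\sum_j\frac{\zeta_j\cos^2\psi_j}{j}.
\]
Thus $\theta_k$ and $y_k/\zeta_k$ are smooth functions of $c$ with bounded derivatives. Also $c=1+O(\e^2)$ and $|Dc\,e|\le C|e|_a$. Let $\Xi_0(\zeta)$ be the image of this point under $\Phi_{-1}^{-1}$. Then (D) holds with $C\e^{1.99}$ in place of $q_0$.

{\bf Step 2: Convergence.} For good $\zeta$, Lemma \ref{iter} applies at every level. Put $\Psi_n=\Phi_{-1}\circ\dots\circ\Phi_{n-1}$. Note that $\e^{1.99}+\sum e_n\le\e^{1.12}$, and that the norms $|\cdot|_{r_n}$ increase with $n$. Hence $D\Psi_n-I$ has norm at most $C\e^{1.12}$ from $|\cdot|_{r_n}$ to $|\cdot|_{r_0}$.

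The points $\Xi_n(\zeta)$ converge to a point $(\phi^0,y^\infty)$, with error at most $Ce_n$ in $|\cdot|_{r_n}$. In particular $y^\infty\in D(\xi^n,R^n/2)$ for all $n$. The maps $\Psi_n(\cdot,y^\infty)$ converge uniformly to a map $\phi\mapsto(\phi+f(\phi),g(\phi))$, with error at most $Ce_n$ in $|\cdot|_{r_0}$. The vectors $\omega^n(y^\infty)$ converge to a vector $\omega$. Statement (i) follows from the closeness of the $\Phi_n^{\pm1}$ to the identity.

For fixed $d$ we have $\langle\nu\rangle^{1/2}\le C_de^{|\nu|}$, so $|P_n|_{r_n}\le C_d\eta_n$ at real points. Consider the orbit of $X_n$ through $\Xi_n(\zeta)$ on a bounded time interval. As $n\to\infty$, its $|\cdot|_{r_n}$-distance from $(\phi^0+\omega\tau,y^\infty)$ tends to zero. Its image under $\Psi_n$ is the given solution of \eqref{sys}. This proves the formula for the solution.

{\bf Step 3: Proof of (ii).} Choose $n$ so that $e_n$ is small. For $J\ge L_n$, let $y^J$ be $y^\infty$ with its coordinates of index above $J$ set to zero. By \eqref{dich}, $y^J\in D_n$, and
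\[
|\Psi_n(\cdot,y^\infty)-\Psi_n(\cdot,y^J)|_{r_0}\le Cr_n^{-1}J^{3-m_0}.
\]
This is small for $J$ large, independently of $d$. By Lemma \ref{adm}, the set $\{y_j=0\text{ for }j>J\}$ is invariant under each generator $\chi$. On this set, the components of $\chi$ of index at most $J$ do not depend on $\theta_j$ for $j>J$. The map $\Phi_{-1}$ has the same two properties by its definition. Therefore the components of $\Psi_n(\cdot,y^J)$ of index at most $J$ involve no angle of index above $J$. This proves (ii).

{\bf Step 4: Proof of (iii).} Choose $n$, independently of $d$, so large that $|\nu|\le K_n$, all indices in $\supp\nu$ are low, and $\rho_n^3\prod(1+k)^{600|\nu_k|}<1$. If $\nu$ belonged to $\mc R$ at this step, it would belong to $\mc R^*$, and (C) would contradict \eqref{good}. So $|\nu\cdot\omega^n(\xi^{n+1})|\ge20K_n\delta_{n+1}$. By (B) and Lemma \ref{iter}, $|\omega_k-\omega_k^n(\xi^{n+1})|\le3\delta_{n+1}$. Hence $|\nu\cdot\omega|\ge17K_n\delta_{n+1}$.
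\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}}\label{s5}

\subsection{Measure estimate}

Let $\mb P$ be the law of independent exponential variables $\zeta_k$ with means $\sigma_k$, conditioned on $\mc C_0$. It is a product measure.

\begin{lemma}\label{measure}
For every $d$ and every choice of the phases, $\mb P(\zeta\text{ is not good})\le\e^{0.093}$.
\end{lemma}

\begin{proof}
Fix a cell $\mc C$ carrying a normal form of level $n$, and use the notation of Section \ref{s3}. Given $\mc C$, the weight $W_n$ is fixed, while $\mc R^*$ depends on the subcell containing $\zeta$. We claim that for every $\nu$,
\begin{equation}\label{one}
\mb P(\nu\in\mc R^*\mid\mc C)\le CK\rho^{1/4}.
\end{equation}
We may assume $0<|\nu|\le K$ and $h(\nu)\le2$. If $\supp\nu$ has no low index, then $|\nu|\le2$, so $\mm(\nu)\ne0$, and $\nu\notin\mc R$ by (B). Assume therefore that
\[
A:=\sum_{k\text{ low}}|\nu_k|a_k>0 .
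\]
Low indices precede high ones, so $\sum_k|\nu_k|a_k\le3A$.

Put $\varphi(\zeta)=\nu\cdot\omega^n(y^n(\zeta))$ on $\mc C$. By (B) and (D), the derivative of $\zeta\mapsto(\omega_k^n(y^n(\zeta)))_{k\ge1}$ differs from the identity by at most $1/30$, in the operator norm of $|\cdot|_a$. This has two consequences. First, $|\varphi|\le2\gamma$ on every subcell for which $\nu\in\mc R$. Second, let $e_k=a_k\operatorname{sign}\nu_k$ for low $k$, and $e_k=0$ otherwise. Then
\[
D\varphi\,e\ge A-3A/30\ge A/2\quad\text{on }\mc C,\qquad \sum_k|e_k|\le A .
\]
So on each line $\zeta+te$, the set of $t$ with $\zeta+te\in\mc C$ and $|\varphi|\le2\gamma$ has length at most $8\gamma/A$.

The conditional density on $\mc C$ is a product $p=\prod p_k$. Each $p_k$ is monotone on the $k$-th side of $\mc C$ and vanishes outside it, so its total variation is $2\sup p_k$. A low index satisfies $k\le L$. Hence both $\sigma_k$ and the length of the $k$-th side are at least $\rho^{-1/4}\delta_{n+1}$, which gives $\sup p_k\le2\rho^{1/4}/\delta_{n+1}$.

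On a line, $p$ is at most half of its total variation along that line. Integrating over all lines parallel to $e$, we obtain
\[
\mb P(|\varphi|\le2\gamma\mid\mc C)\le\frac{8\gamma}A\cdot\frac12\int|\pa_ep|\le\frac{8\gamma}A\sum_k|e_k|\sup p_k\le CK\rho^{1/4}.
\]
This proves \eqref{one}.

By \eqref{one}, (C) and Markov's inequality, the conditional probability that \eqref{good} fails is at most
\[
2^{n+2}\cdot\rho^{-0.01}\cdot10\cdot CK\rho^{1/4}\le\rho_n^{0.239}.
\]
Summing over $n$ proves the lemma, since $0.39\cdot0.239>0.093$.
\end{proof}

\subsection{Global stability}\label{s52}

It suffices to prove Theorem \ref{th2}. For the datum $\e(u,v)$, with $(u,v)$ distributed according to $\mu_g$, the variables $\zeta_k$ and $\psi_k$ in \eqref{data} are independent. The $\zeta_k$ are exponential with means $\sigma_k=\e^2/(4k^2w_k)$. The ball $B_w(\e)$ is the event
\[
\sum_k\frac{\zeta_k}{k^2\sigma_k}<1 .
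\]
Its probability is a positive absolute constant, and on it $\zeta_k<k^2\sigma_k$ for all $k$. The $\sigma_k$ decrease, and $\sigma_k\le\e_1^2k^{-m_0}$ with $\e_1=\e/\sqrt{\min(c_w,1)}$. We apply the preceding results with $\e_1$ in place of $\e$.

Let $\mc G_d\subset B_w(\e)$ be the set of data whose truncation to the first $d$ modes is good. It is a Borel set, since each step of the construction depends on the phases in a Borel way. By Lemma \ref{measure} and Fubini's theorem,
\[
\mu\big(\e(u,v)\notin\mc G_d\big)\le C\e_1^{0.093}\le\e^{1/11}.
\]
Let $\mc V_\e$ be the set of data that have all $\zeta_k>0$ and belong to $\mc G_d$ for infinitely many $d$. Fatou's lemma gives \eqref{meas}.

Fix a datum in $\mc V_\e$, and consider the solutions issued from its good truncations. The ratio of $y_k$ to $k^2I_k/2$ lies between $1/c$ and $c$, and $c=1+O(\e_1^2)$. By Theorem \ref{kam}(i), these solutions satisfy
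\[
|I_k(t)-I_k(0)|\le C\e_1^{1.12}I_k(0)\le\e I_k(0)\qquad(t\in\mb R,\ k\le d).
\]
They therefore stay in the set $\{I_k\le2I_k(0)\text{ for all }k\}$. This set is compact in $\mc H_w$, and on it the norm topology is the product topology. Each coordinate is Lipschitz in time, uniformly in $d$. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly to a solution of \eqref{K} in $C(\mb R;\mc H_w)$. This solution has the given datum and satisfies \eqref{stab}. By uniqueness \cite{AP}, it is the solution of the Cauchy problem.

\subsection{Almost periodicity}

By Theorem \ref{kam}(i) and (ii), we may pass to a further subsequence along which the functions $f_k,g_k$ converge uniformly on $\mb T^{\mb N}$ and the numbers $\omega_k$ converge. We may also assume that $\phi_0^0$ converges, and that $\phi_k^0$ converges modulo $4\pi$ for $k\ge1$. The limit functions are continuous. By (iii), the limit frequencies $(\omega_k)_{k\ge1}$ are rationally independent.

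From now on $\phi$, $\phi^0$ and $\omega$ denote the components with $k\ge1$, and $\phi$ lies in $\mc T=(\mb R/4\pi\mb Z)^{\mb N}$. With the appropriate lift of $\phi^0$, the solution is given by
\begin{equation}\label{lim}
z_k=\sqrt{g_k(\phi)}\,e^{\ii(\phi_k+f_k(\phi))/2},\qquad \e_1^2t=\phi_0^0+\omega_0\tau+f_0(\phi),\qquad \phi=\phi^0+\omega\tau .
\end{equation}
Every $g_k$ is positive and $f$ is $\frac12$-Lipschitz. So the first formula defines a continuous injective map $U:\mc T\to\mc H_w$, once we return from $z$ to $(u,v)$.

It remains to undo the change of time. We have $\frac12\le dt/d\tau\le1$, and in particular $\omega_0>0$. The function $\tau\mapsto\omega_0\tau+f_0(\phi+\omega\tau)$ has difference quotients in $[\e_1^2/2,\e_1^2]$ when $\phi$ lies on the orbit of $\phi^0$. This orbit is dense, so the same holds for every $\phi\in\mc T$. It follows that
\[
H(\phi)=\phi+\omega f_0(\phi)/\omega_0
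\]
maps each line $\phi+\omega\mb R$ bijectively onto itself. Thus $H$ is a continuous bijection of the compact space $\mc T$, hence a homeomorphism. By \eqref{lim},
\[
H(\phi^0+\omega\tau)=H(\phi^0)+\frac{\e_1^2}{\omega_0}\,\omega t .
\]
The solution is therefore $U\circ H^{-1}\big(H(\phi^0)+\e_1^2\omega t/\omega_0\big)$. Translating and halving the angles gives the map $\mc U$, with $\Omega_k=\e_1^2\omega_k/(2\omega_0)$. This completes the proof of Theorems \ref{th1} and \ref{th2}. \qed

\begin{thebibliography}{99}
\bibitem{AM} M. Aizenman, S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, Comm. Math. Phys. 157 (1993).
\bibitem{AP} A. Arosio, S. Panizzi, On the well-posedness of the Kirchhoff string, Trans. Amer. Math. Soc. 348 (1996), 305--330.
\bibitem{BH20} P. Baldi, E. Haus, On the existence time for the Kirchhoff equation with periodic boundary conditions, Nonlinearity 33 (2020).
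\bibitem{BH22} P. Baldi, E. Haus, Longer lifespan for many solutions of the Kirchhoff equation, SIAM J. Math. Anal. 54 (2022).
\bibitem{BG} D. Bambusi, B. Gr\'ebert, Birkhoff normal form for partial differential equations with tame modulus, Duke Math. J. 135 (2006).
\bibitem{BHMP} D. Bambusi, E. Haus, S. Marrocco, M. Procesi, On the integrability of the Kirchhoff--Pohozaev equation on tori and the classification of its solutions, arXiv:2609.01891.
\bibitem{BFG} J. Bernier, E. Faou, B. Gr\'ebert, Rational normal forms and stability of small solutions to nonlinear Schr\"odinger equations, Ann. PDE 6 (2020).
\bibitem{BGR} J. Bernier, B. Gr\'ebert, T. Robert, Infinite dimensional invariant tori for nonlinear Schr\"odinger equations, arXiv:2412.11845.
\bibitem{BP} J. Bernier, M. Procesi, Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations, arXiv:2610.26044.
\bibitem{Be} S. Bernstein, Sur une classe d'\'equations fonctionnelles aux d\'eriv\'ees partielles, Izv. Akad. Nauk SSSR Ser. Mat. 4 (1940).
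\bibitem{BCGP} L. Biasco, L. Corsi, G. Gentile, M. Procesi, Asymptotically full measure sets of almost-periodic solutions for the NLS equation, preprint (2024).
\bibitem{BMP} L. Biasco, J. E. Massetti, M. Procesi, Almost periodic invariant tori for the NLS on the circle, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 38 (2021).
\bibitem{Bo} J. Bourgain, On invariant tori of full dimension for 1D periodic NLS, J. Funct. Anal. 229 (2005).
\bibitem{CKV} L. Campos, R. Killip, M. Visan, Existence and equicontinuity of solutions to the Kirchhoff--Pohozaev wave equation, arXiv:2608.25047.
\bibitem{Co} H. Cong, The existence of full dimensional KAM tori for nonlinear Schr\"odinger equation, Math. Ann. 390 (2024).
\bibitem{GG08} M. Ghisi, M. Gobbino, Spectral gap global solutions for degenerate Kirchhoff equations, arXiv:0807.4381.
\bibitem{GG26} M. Ghisi, M. Gobbino, Billiards, refraction, and blow-up for Kirchhoff equations, arXiv:2609.14502.
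\bibitem{Ku} S. Kuksin, Fifteen years of KAM for PDE, Amer. Math. Soc. Transl. Ser. 2, 212 (2004), 237--258.
\bibitem{KP} S. Kuksin, J. P\"oschel, Invariant Cantor manifolds of quasi-periodic oscillations for a nonlinear Schr\"odinger equation, Ann. of Math. 143 (1996).
\bibitem{LX} J. Liu, D. Xiang, Almost global solutions of Kirchhoff equation, arXiv:2505.01248.
\bibitem{Mo} R. Montalto, Quasi-periodic solutions of forced Kirchhoff equation, arXiv:1602.05093.
\bibitem{Ni} K. Nishihara, On a global solution of some quasilinear hyperbolic equation, Tokyo J. Math. 7 (1984).
\bibitem{TL} Z. Tong, Y. Li, Nonpersistence of full-dimensional tori with polynomial decay in nonlinear Schr\"odinger equations, arXiv:2610.22072.
\bibitem{WY} X. Wang, J. You, Admissible Fourier lengths, KAM reducibility, and spectral applications, arXiv:2609.11025.
\end{thebibliography}

\end{document}
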